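# Quasiconformal structures on open four-manifolds and Yang–Mills energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\mathbb R^4$ carries continuum many inequivalent quasiconformal structures, and continuum many inequivalent Lipschitz structures. More strongly, every domain in $\mathbb R^4$ is homeomorphic to continuum many domains in $\mathbb R^4$, no two of which are related by a locally quasiconformal homeomorphism. The proof uses a real-valued minimax of the Yang–Mills energy. It is a quasiconformal invariant, and it increases strictly along a radial family built from Casson handles.

## Introduction

### 0.A Earlier work on quasiconformal and smooth structures

A homeomorphism $f$ between open subsets of $\mathbb R^n$ is *locally quasiconformal* (LQC) if $f\in W^{1,n}_{loc}$ and $|Df|^n\le H|\det Df|$ almost everywhere, for a locally bounded function $H$. Locally bi-Lipschitz homeomorphisms are LQC. Atlases with transition maps of these two kinds define quasiconformal and Lipschitz structures. Equivalences of such structures are not subject to any bound at infinity.

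Sullivan proved that a topological manifold of dimension $n\ne4$ has exactly one structure of each kind, up to equivalence [Su, TV]. In particular, homeomorphic domains in $\mathbb R^n$ are LQC homeomorphic when $n\neq 4$. Donaldson and Sullivan showed that existence and uniqueness both fail for closed four-manifolds [DS]. Together with Freedman's work [F], this gives an exotic quasiconformal structure on $\mathbb R^4$.

Much more is known in the smooth category. Taubes obtained continuum many smoothings of $\mathbb R^4$ from gauge theory on manifolds with periodic ends [T2]. DeMichelis and Freedman found such a family among open subsets of the standard $\mathbb R^4$ [DF], and Gompf extended these results to many other open manifolds [G4]. The proofs use moduli spaces over a periodic end which is glued by a hypothetical diffeomorphism. Other invariants of open four-manifolds come from smooth embeddings [Ta], minimal genera [G5] and Floer homology [EHL].

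To our knowledge, it has remained open whether the uncountability theorems hold in the quasiconformal or the Lipschitz category. We prove that they hold in both.

### 0.B The Yang–Mills constant

Unless otherwise stated, manifolds are smooth and four-dimensional. A *piece* is a compact submanifold of codimension zero. A *bundle* is a smooth oriented Euclidean vector bundle of rank three, and connections are smooth and orthogonal. Using the norm $|\zeta|^2=-\operatorname{tr}\zeta^2$ on skew matrices, put
$$\mathcal E_g(A;K)=\frac1{8\pi^2}\int_K|F_A|_g^2\,\mathrm{vol}_g .$$
The integrand is conformally invariant, and it dominates $|\operatorname{tr}(F_A\wedge F_A)|$. An anti-self-dual (ASD) connection on a closed manifold has energy $-p_1$.

**Definition 0.1.** Let $M$ be a manifold without boundary and let $w\in H^2(M;\mathbb Z_2)$. For a piece $K$ and a Riemannian metric $g$, let $y(K,g,w)$ be the infimum of $\mathcal E_g(A;K)$ over all connections on bundles over $K$ with $w_2=w|K$. The *Yang–Mills constant* is
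$$\mathrm{YM}(M,w)=\sup_{K,g}\,y(K,g,w)\in[0,\infty].$$

Metrics can be prescribed independently on disjoint pieces. Hence, for disjoint open subsets $M_1,\dots,M_l$ of $M$,
$$\sum_i\mathrm{YM}(M_i,w)\le \mathrm{YM}(M,w).\tag{0.1}$$

### 0.C Outline of the argument

The K3 surface has a bundle with $p_1=-6$ and nonzero Donaldson invariant, so the corresponding constant is at most $6$. Each embedded $(-2)$-sphere on which $w$ is odd accounts for at least $1/2$ of this. In the complement of nine such spheres, after one blow-up, we find an open set $U$ with three properties:

- it is homeomorphic to $2\overline{\mathbb{CP}}{}^2\setminus pt$;
- it has $w^2\equiv2\pmod 4$;
- its end is the end of a topological open ball in $\mathbb R^4$.

By (0.1), the constant of $U$ is at most $3/2$. On the other hand, a connection on $U$ which is trivial near the end has energy at least $2$. So an almost minimizing connection cannot be nearly trivial on a spherical shell near the end, and each shell adds a definite amount to the constant.

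That a simply connected neck of small energy can be trivialized is a basic point of [T2] and of Donaldson's connected sum arguments [DK]. Radial families, and the final counting argument, come from [DF, G4]. The use of measurable conformal structures comes from [DS]. The minimax lets us combine these ideas without constructing moduli spaces on open or non-smooth manifolds.

### 0.D Main results

**Theorem 0.1.** *Every domain in $\mathbb R^4$ is homeomorphic to continuum many domains in $\mathbb R^4$, no two of which are LQC homeomorphic. In particular, $\mathbb R^4$ has continuum many inequivalent quasiconformal structures and continuum many inequivalent Lipschitz structures.*

**Theorem 0.2.** *Let $X$ be a connected open manifold, each piece of which embeds smoothly in $n\overline{\mathbb{CP}}{}^2$ for some $n\geq 0$. Let $M$ be any connected manifold without boundary. Then $M\#X$ has continuum many smooth structures, no two of which are LQC homeomorphic.*

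Taking $X=\mathbb R^4$ covers the complement of a point in any connected smooth four-manifold, orientable or not. Both theorems rest on the next two propositions.

**Proposition 0.1.** *If $f$ is an LQC homeomorphism of $M$ onto an open subset of $M'$, then $\mathrm{YM}(M,f^*w)\le\mathrm{YM}(M',w)$ for all $w\in H^2(M';\mathbb Z_2)$.*

The dilatation of $f$ does not enter this inequality.

**Proposition 0.2.** *There are nested open sets $U_t\subset2\overline{\mathbb{CP}}{}^2$, $t\ge1$, each homeomorphic to $2\overline{\mathbb{CP}}{}^2\setminus pt$, such that $\mathrm{YM}(U_t,w_2(U_t))$ is strictly increasing in $t$ and bounded by $3/2$. Consequently $U_t$ has no LQC embedding in $U_s$ when $s<t$.*

Proposition 0.1 is proved in Sections 1 and 2. Sections 3 and 4 construct $U$. Section 5 proves Proposition 0.2 and the theorems.

### 0.E Further questions

We do not treat arbitrary open four-manifolds, since our argument needs a simply connected shell. We also do not know whether the function in Proposition 0.2 is continuous. Finally, for the radial family of exotic $\mathbb R^4$'s below, we prove that each LQC type occurs at most countably often. We do not know whether its members are all distinct.

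## 1 Connections of small energy

### 1.A Local gauges

We use Uhlenbeck's theorem ([U]; see [We, Theorem B] for general metrics). Given a Riemannian four-manifold, there is $\epsilon_0>0$ such that every point is the centre of arbitrarily small balls $B$ with the following property. Each connection with $\mathcal E(A;B)<\epsilon_0$ has a trivialization $\tau$ over $B$ in which
$$A=d+a,\qquad d^*a=0,\qquad \|a\|_{W^{1,2}(B)}\le C_B\|F_A\|_{L^2(B)}.\tag{1.1}$$
By elliptic regularity, $\tau$ is smooth in the interior. On the overlap of two such balls, $u_{\alpha\beta}=\tau_\alpha\tau_\beta^{-1}$ satisfies
$$du_{\alpha\beta}=u_{\alpha\beta}a_\beta-a_\alpha u_{\alpha\beta}.\tag{1.2}$$
Since $W^{1,2}\subset L^4$, bounds on $a_\alpha$ and $a_\beta$ in $W^{1,2}$ give a bound on $u_{\alpha\beta}$ in $W^{2,2}$. The Coulomb condition also gives uniform control (compare [T1]).

**Sublemma 1.1.** *Consider a sequence of connections with $a_\alpha^j,a_\beta^j\to0$ in $W^{1,2}$. Then $du^j_{\alpha\beta}\to0$ in $L^4$, and a subsequence of $u^j_{\alpha\beta}$ converges locally uniformly on $B_\alpha\cap B_\beta$ to a locally constant map.*

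*Proof.* The first statement follows from (1.2). Write $u=u^j_{\alpha\beta}$. Applying $d^*$ to (1.2) gives
$$|\Delta u|\le C(|a_\alpha|^2+|a_\beta|^2).$$
On a ball $D\Subset B_\alpha\cap B_\beta$ write $u=v+h$, where $h$ is harmonic and $v|\partial D=0$. The Green function is bounded by $C\,d(x,z)^{-2}$, and Hardy's inequality gives
$$\sup_z\int_D|a|^2\,d(x,z)^{-2}\,dx\le C\|a\|^2_{W^{1,2}}.$$
Thus $v\to0$ uniformly. Also $\Delta u\to 0$ in $L^2$, so $dv$ and $dh$ tend to zero in $L^2$. Hence the oscillation of $h$ on each compact subset of $D$ tends to zero. Compactness of $SO(3)$ and a diagonal argument finish the proof. ∎

**Lemma 1.1.** *Let $L$ be a piece with a metric, and let $K\subset\operatorname{int}L$ be a piece all of whose loops are null-homotopic in $L$. For each $\eta>0$ there is $\delta>0$ such that every connection with $\mathcal E(A;L)<\delta$ can be written over $K$ as $d+a$, with $\|a\|_{L^4(K)}<\eta$.*

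*Proof.* Let $A_j$ be connections on bundles $\xi_j$, with energy tending to zero. It suffices to find the required trivializations along a subsequence.

Remove a thin collar from $L$ to obtain a piece $L'\supset K$. Cover $L'$ by finitely many balls $B'_\alpha\Subset B_\alpha\subset L$, with $B_\alpha$ as in (1.1). By Sublemma 1.1 we may assume that the transition functions converge to a locally constant cocycle $u^\infty_{\alpha\beta}$. This defines a flat bundle $(\xi_\infty,A_\infty)$ near $L'$, with trivializations $\tau^\infty_\alpha$.

Choose $\rho_\alpha\in C_c^\infty(B_\alpha)$ with sum $1$ near $L'$, and put
$$\Phi_j=\sum_\alpha\rho_\alpha(\tau^j_\alpha)^{-1}\tau_\alpha^\infty:\xi_\infty\to\xi_j .$$
Over $B'_\beta\cap L'$ its matrix is $\sum_\alpha\rho_\alpha u^j_{\beta\alpha}u^\infty_{\alpha\beta}$. This tends uniformly to the identity, and its derivative tends to zero in $L^4$. The same is then true of the isometry $\Psi_j=\Phi_j(\Phi_j^T\Phi_j)^{-1/2}$. Hence $\Psi_j^*A_j-A_\infty\to0$ in $L^4(L')$. By hypothesis, $A_\infty$ has trivial holonomy over $K$. ∎

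### 1.B Cutting off along a hypersurface

**Corollary 1.1.** *Let $Y\times[0,1]\subset\operatorname{int}L$ be a collar of a closed hypersurface all of whose loops are null-homotopic in $L$. For each $\eta>0$ there is $\delta>0$ with the following property. If $\mathcal E(A;L)<\delta$, there is a connection over the collar, of energy less than $\eta$, which equals $A$ near $Y\times0$ and is a product connection near $Y\times1$.*

*Proof.* Write $A=d+a$ on the collar by Lemma 1.1. For a fixed cut-off function $\chi$, the curvature of $d+\chi a$ is
$$\chi F_A+d\chi\wedge a+(\chi^2-\chi)\,a\wedge a.$$
This is small in $L^2$ when $\|F_A\|_{L^2}$ and $\|a\|_{L^4}$ are small. ∎

On a closed oriented simply connected topological four-manifold, write $w^2\in\mathbb Z_4$ for the square of any integral lift of $w$.

**Lemma 1.2.** *Let $U$ be homeomorphic to $P\setminus pt$, where $P$ is closed, oriented and simply connected. Let $A$ be a connection on a bundle over $U$ with $w_2=w$. Suppose that $A$ is a product connection outside a compact set. Then*
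$$-\frac1{8\pi^2}\int_U\operatorname{tr}(F_A\wedge F_A)$$
*is an integer congruent to $w^2$ modulo $4$.*

*Proof.* The trivialization at infinity extends the bundle over $P$. By Chern–Weil theory with compact supports, the integral is its Pontryagin number. The congruence $p_1\equiv w_2^2 \pmod 4$ holds for every $SO(3)$-bundle [DW]. ∎

## 2 Quasiconformal invariance

### 2.A Measurable metrics

Fix a smooth metric $g_0$. The energy of a smooth connection makes sense for any measurable metric $c$ with $\Lambda^{-1}g_0\le c\le\Lambda g_0$, and so $y(K,c,w)$ is defined. The next lemma is a variant of Sedlacek's direct method [Se].

**Lemma 2.1.** *Let $K_1\subset\operatorname{int}K_2$ be pieces. Let $g_j$ be smooth metrics on $K_2$ with $\Lambda^{-1}g_0\le g_j\le\Lambda g_0$, converging almost everywhere to $c$. Then*
$$y(K_1,c,w)\le\liminf_j\,y(K_2,g_j,w).$$

*Proof.* Call the right side $m$. We pass to subsequences freely. Choose connections $A_j$ on bundles $\xi_j$ with $w_2=w$ and $\mathcal E_{g_j}(A_j;K_2)\to m$. Their $g_0$-energy measures are bounded, so we may assume that they converge weakly to a measure $\mu$.

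*Step 1: removing concentration.* Only finitely many points of $\operatorname{int}K_2$ have $\mu$-mass at least $\epsilon_0$. In coordinates centred at one of them, consider the annuli $L_r=\{r\le|x|\le4r\}$. We have $\mu(L_r)\to0$ as $r\to0$.

In the Euclidean metric these annuli are simply connected and conformally equivalent. So Corollary 1.1 applies to them with $\delta$ independent of $r$. Given $\eta>0$, fix $r$ small. For large $j$ we can then replace $(\xi_j,A_j)$ inside $\{|x|\le3r\}$ by a connection of Euclidean energy less than $\eta$, which is a product on $\{|x|\le 2r\}$.

This does not change $w_2$, which is determined on the complement of the balls. All the metrics involved are uniformly comparable. Thus, at the cost of an arbitrarily small increase in $m$, we may assume that $\limsup\mathcal E_{g_j}(A_j;K_2)\le m$ and that $\mu$ has no atom of mass at least $\epsilon_0$ in $\operatorname{int}K_2$.

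*Step 2: a weak limit.* Cover $K_1$ by finitely many balls $B_\alpha\Subset\operatorname{int}K_2$ as in (1.1), with $\mu(\overline B_\alpha)<\epsilon_0$. For large $j$ the gauges $\tau^j_\alpha$ exist. Choose $\psi_\alpha\in C_c^\infty(B_\alpha)$ with $\sum\psi_\alpha^2=1$ on a piece $K'$ containing $K_1$ in its interior. Choose $\chi_\alpha\in C_c^\infty(B_\alpha)$ equal to $1$ on the support of $\psi_\alpha$. Over $K'$ put
$$\iota_j=(\psi_\alpha\tau^j_\alpha)_\alpha:\xi_j\to\mathbb R^N,\qquad P_j=\iota_j\iota_j^T,\qquad b_j=\operatorname{diag}(\chi_\alpha a^j_\alpha).$$
Then $\iota_j$ is an isometric embedding, and $P_j$ is the orthogonal projection onto its image. Since $\sum\psi_\alpha d\psi_\alpha=0$, we have $A_j=\iota_j^T(d+b_j)\iota_j$. By the Gauss equation, $\iota_j$ identifies the curvature of $A_j$ with $\Theta(P_j,b_j)$, where
$$\Theta(P,b)=P\,(db+b\wedge b+DP\wedge DP)\,P,\qquad DP=dP+[b,P].\tag{2.1}$$

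The blocks of $P_j$ are $\psi_\alpha\psi_\beta u^j_{\alpha\beta}$. So we may assume $P_j\rightharpoonup P$ in $W^{2,2}$ and $b_j\rightharpoonup b$ in $W^{1,2}$. We may also assume that $P_j\to P$ almost everywhere, and that $dP_j$ and $b_j$ converge strongly in $L^3$. Hence $\Theta(P_j,b_j)\to\Theta(P,b)$ as distributions. Being bounded in $L^2$, the sequence converges weakly in $L^2$.

Write $|\Theta|^2_{g_j}\mathrm{vol}_{g_j}=|S_j\Theta|^2_{g_0}\mathrm{vol}_{g_0}$, where $S_j$ is a positive symmetric endomorphism of the bundle of two-forms. The $S_j$ are uniformly bounded and converge almost everywhere to the corresponding endomorphism $S$ for $c$. Therefore $S_j\Theta(P_j,b_j)\rightharpoonup S\Theta(P,b)$ in $L^2$, and
$$\frac1{8\pi^2}\int_{K'}|\Theta(P,b)|_c^2\,\mathrm{vol}_c\le m.\tag{2.2}$$

*Step 3: smoothing.* The map $P$ is a $W^{1,4}$ map into the Grassmannian of rank three projections. In dimension four, the Poincaré inequality shows that its mollifications lie uniformly close to the Grassmannian (this is the argument of [SU]). Projecting back, we obtain smooth maps $P'_k$ into the Grassmannian which converge to $P$ in $W^{1,4}$ and almost everywhere, on a fixed neighbourhood of $K_1$.

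Choose smooth skew-symmetric $b'_k\to b$ in $W^{1,2}$. By (2.1) and dominated convergence, $\Theta(P'_k,b'_k)\to\Theta(P,b)$ in $L^2(K_1)$. In view of (2.2), it remains to show that, for large $k$, the image of $P'_k$ over $K_1$ has $w_1=0$ and $w_2=w$.

We use slicing, as in [Wh]. Let $\sigma:\Sigma\to K_1$ be a smooth map of a closed curve or surface. Embed the ambient manifold in a Euclidean space, with nearest point projection $\pi$, and put $\sigma_v=\pi(\sigma+v)$ for small vectors $v$. For each $x\in\Sigma$ the map $v\mapsto\sigma_v(x)$ is a submersion. So Fubini's theorem gives
$$\int\|G\circ\sigma_v\|^4_{W^{1,4}(\Sigma)}\,dv\le C\|G\|^4_{W^{1,4}}$$
for smooth $G$, and likewise for the $L^4$ norms.

Apply this to $G=P_k-P'_k$. We find $v_k$ such that $(P_k-P'_k)\circ\sigma_{v_k}$ is bounded in $W^{1,4}(\Sigma)$ and tends to zero in $L^4(\Sigma)$. Since $\dim\Sigma\le2$, it tends to zero uniformly. Hence, for large $k$, the images of $P_k$ and $P_k'$ pull back to isomorphic bundles over $\Sigma$. Finitely many maps $\sigma$ generate $H_1(K_1;\mathbb Z_2)$ and $H_2(K_1;\mathbb Z_2)$, so the two bundles have the same $w_1$ and $w_2$. ∎

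### 2.B Pulling back connections

We use the following standard facts [V]. Inverses and compositions of LQC homeomorphisms are LQC. Such maps preserve null sets, have invertible differential almost everywhere, and satisfy the change of variables formula.

*Proof of Proposition 0.1.* By (0.1) we may assume that $f$ is onto. Take a piece $K\subset M$ and a metric $g$ on $M$. Choose pieces in $M'$ with $f(K)\subset\operatorname{int}K_1$ and $K_1\subset\operatorname{int}K_2$, and a smooth metric $g_0$ on $M'$.

Let $c$ be the measurable metric conformal to $f_*g$ with the same volume density as $g_0$. The dilatation of $f$ is bounded on $f^{-1}(K_2)$, so $c$ is uniformly comparable to $g_0$ on $K_2$. Mollifying $c$ gives metrics $g_j$ as in Lemma 2.1. Thus
$$y(K_1,c,w)\le\mathrm{YM}(M',w).$$

Let $A$ be a connection over $K_1$ with $w_2=w$. Since $f$ is continuous and lies in $W^{1,4}_{loc}$, there are smooth maps $f_k:K\to K_1$ converging to $f$ uniformly and in $W^{1,4}$. They need not be injective. For large $k$, the smooth connection $f_k^*A$ lives on a bundle with $w_2=f^*w$. Its curvature is quadratic in $Df_k$, so
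$$\lim_k\mathcal E_g(f_k^*A;K)=\frac1{8\pi^2}\int_K|f^*F_A|^2_g\,\mathrm{vol}_g=\mathcal E_c(A;f(K)).$$
The last equality uses conformal invariance and change of variables. Hence $y(K,g,f^*w)\le y(K_1,c,w)$. Now take the supremum over $K$ and $g$. ∎

## 3 Energy bounds inside the K3 surface

### 3.A An upper bound and a lower bound

Cohomology classes are always extended by zero over blow-ups.

Let $w\in H^2(K3;\mathbb Z_2)$ satisfy $w^2\equiv2\pmod4$. The ASD moduli space of the bundle with $w_2=w$ and $p_1=-6$ has dimension $-2p_1-3(1+b^+)=0$. Its Donaldson invariant is $\pm1$ ([DK, Section 9.1]; for all such $w$ this is the constant term of the series $\pm\exp(Q/2)$ in [KM]). By the blow-up formula [FS], the same holds on $K3\#n\overline{\mathbb{CP}}{}^2$. This is the only fact about moduli spaces that we need.

**Lemma 3.1.** *For such $w$ and all $n\ge0$, we have $\mathrm{YM}(K3\#n\overline{\mathbb{CP}}{}^2,w)\le6$.*

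*Proof.* A generic metric admits an ASD connection of energy $6$. Every metric is a $C^0$ limit of generic metrics, and a $C^0$-small change of metric multiplies all energies by factors uniformly close to $1$. ∎

**Lemma 3.2.** *Let $\nu$ be an open tubular neighbourhood of a sphere of square $-2$, and let $w$ be the nonzero class in $H^2(\nu;\mathbb Z_2)$. Then $\mathrm{YM}(\nu,w)\ge1/2$.*

*Proof.* Identify $\nu$ with the line bundle $\mathcal O(-2)$ over $\mathbb{CP}^1$. Fibrewise squaring gives a smooth map $q:\mathcal O(-1)\to\mathcal O(-2)$. It is the identity on the zero section and a double covering elsewhere.

Give $\nu$ a metric with cylindrical end $\mathbb{RP}^3\times[0,\infty)$, and let $K_T$ be the piece ending at an integer $T$. Given $\eta>0$, take $\delta$ from Corollary 1.1 for $L=S^3\times[0,1]$, and let $T>1/\delta$.

Suppose $A$ has $w_2=w$ and $\mathcal E(A;K_T)\le1/2$. Then $q^*A$ has energy less than $\delta$ on some segment $S^3\times[i,i+1]$. Cut it off there, and extend by the product connection. We obtain a connection on $\mathcal O(-1)=\overline{\mathbb{CP}}{}^2\setminus pt$ with $w_2\ne0$. Its Chern–Weil integral is odd by Lemma 1.2, so
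$$1\le\frac1{8\pi^2}\int_{q^{-1}K_T}|q^*\operatorname{tr}(F_A\wedge F_A)|+\eta\le2\,\mathcal E(A;K_T)+\eta .$$
Thus $\mathrm{YM}(\nu,w)\ge(1-\eta)/2$ for every $\eta>0$. ∎

### 3.B The nucleus

Gompf's nucleus $N_2$ is obtained by attaching two-handles to $D^4$ along a $0$-framed right-handed trefoil and a $(-2)$-framed meridian. It is simply connected, and its boundary is a homology sphere. The group $H_2(N_2)$ has a basis $a,b$ with $a^2=b^2=0$ and $a\cdot b=1$. There is a smooth decomposition
$$K3=N_2\cup\Phi,$$
where $\Phi$ is the Milnor fibre of $x^2+y^3+z^{11}$ [G3, GS]. Let $w_0$ be the mod $2$ Poincaré dual of $a+b$.

**Proposition 3.1.** *For all $n\ge0$, we have $\mathrm{YM}(\operatorname{int}N_2\#n\overline{\mathbb{CP}}{}^2,w_0)\le3/2$.*

*Proof.* Let $T_k$ be the Chebyshev polynomials. Up to scaling the variables, $x^2+T_3(y)-T_{11}(z)$ is a deformation of $x^2+y^3+z^{11}$ by terms of lower weight. Its regular fibres are diffeomorphic to $\operatorname{int}\Phi$. It has twenty nondegenerate critical points, whose vanishing cycles form a basis of $H_2(\Phi)$ [AGV]. Exactly ten of these points have critical value $0$. In a nearby fibre, their vanishing cycles are disjoint $(-2)$-spheres $S_1,\dots,S_{10}$.

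The form on $H_2(\Phi)$ is even and unimodular. So there is a class $v$ with $v\cdot S_i=1$ for $i\le9$ and $v\cdot S_{10}=0$. Replacing $v$ by $v+S_{10}$ changes $v^2$ by $-2$ and keeps the first nine pairings. We may therefore assume $v^2\equiv0\pmod4$.

The mod $2$ dual $w$ of $a+b+v$ has $w^2\equiv2\pmod 4$. It restricts to $w_0$ on $N_2$, and it is odd on $S_1,\dots,S_9$. By (0.1) and Lemmas 3.1 and 3.2,
$$\mathrm{YM}(\operatorname{int}N_2\#n\overline{\mathbb{CP}}{}^2,w_0)+\tfrac92\le6 .\qquad ∎$$

## 4 A topological summand whose end lies in $\mathbb R^4$

Put $N=N_2\#\overline{\mathbb{CP}}{}^2$, with exceptional class $e$. The classes
$$e_1=a+e,\qquad e_2=b+e,\qquad h=a+b+e$$
form an orthogonal basis of $H_2(N)$, with squares $-1,-1,1$. The class $w_0$ is odd on both $e_1$ and $e_2$.

**Proposition 4.1.** *There are open sets $U\subset\operatorname{int}N$ and $R\subset\mathbb R^4$, and pieces $K_U\subset U$ and $K_R\subset R$, with the following properties.*

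1. *$R$ is homeomorphic to $\mathbb R^4$.*
2. *$U$ is homeomorphic to $2\overline{\mathbb{CP}}{}^2\setminus pt$ and embeds smoothly in $2\overline{\mathbb{CP}}{}^2$.*
3. *$H_2(U)$ maps isomorphically onto the span of $e_1,e_2$.*
4. *$U\setminus\operatorname{int}K_U$ is diffeomorphic to $R\setminus\operatorname{int}K_R$.*

The proof follows the construction of small exotic $\mathbb R^4$'s by Casson and Freedman [C, DF], with two exceptional spheres added to the configuration. In this section the letters $A,B,E$ denote spheres.

### 4.A Two systems of spheres

By a slam-dunk, $\partial N_2$ is $1/2$-surgery on the right-handed trefoil. This is surgery on the Borromean rings with coefficients $1,1,1/2$. The last two surgeries are performed on an unlink and give $S^3$. Hence $\partial N_2$ is also $+1$-surgery on a knot. Let $N''$ be the trace of that surgery, and put $N'=N''\#2\overline{\mathbb{CP}}{}^2$.

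The smooth manifolds $N$ and $N'$ are simply connected. They have the same homology sphere as boundary, and both have intersection form $\langle1\rangle\oplus2\langle-1\rangle$. So they are homeomorphic [F, B], and therefore stably diffeomorphic [G1]. After further stabilization, any given automorphism of the intersection form, extended by the identity, is induced by a diffeomorphism ([Wa]; see [Sa] for manifolds with boundary). Thus for some $k$ we can identify
$$W=N\#k(S^2\times S^2)=N'\#k(S^2\times S^2)$$
in such a way that the two standard hyperbolic bases agree in homology, and the exceptional spheres $E_1,E_2\subset N'$ represent $e_1,e_2$.

Let $A_i$ be the spheres $S^2\times pt$ of the first decomposition, and $B_i$ the spheres $pt\times S^2$ of the second. Put
$$A=\bigcup A_i,\qquad C=\bigcup B_i\cup E_1\cup E_2.$$
Each of $A$ and $C$ is a disjoint union of embedded spheres with simply connected complement. We make them transverse. We have $A_i\cdot B_j=\delta_{ij}$ and $A_i\cdot E_l=0$.

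**Lemma 4.1.** *After an isotopy of $A$, the complement of $A\cup C$ is simply connected. Moreover, all points of $A\cap C$, except one in each $A_i\cap B_i$, are paired by framed immersed Whitney discs with disjoint embedded boundaries and with interiors in this complement.*

*Proof.* Let $G=\pi_1(W\setminus(A\cup C))$. The intersection matrix of the spheres is unimodular, so $G$ is perfect. It is normally generated by the meridians of $A$, and also by those of $C$.

If we make all conjugates of the former commute with all conjugates of the latter, the quotient is abelian, and hence trivial. Since $G$ is finitely generated, finitely many of these relations suffice. Each is realized by a finger move of $A$ through $C$ [C], and such a move is an isotopy of $A$. This proves the first statement.

Now each $A_i$ has an immersed transverse sphere meeting $A\cup C$ in just one point. Its class differs from $[B_i]$ by a class orthogonal to all spheres of $A\cup C$. Such a class comes from the complement, where it is spherical. So we may choose the transverse sphere in the class $[B_i]$. Its square is then zero, and we can frame it by adding local kinks.

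Pair the excess intersection points and choose disjoint Whitney arcs. The Whitney circles bound immersed discs with interiors in the complement. Correct their framings by boundary twists along $A$, and remove the resulting intersections with $A$ by summing with the framed transverse spheres [FQ, Chapter 1]. ∎

### 4.B Attaching Casson handles

We use the following results of Casson and Freedman ([C]; [F, Theorems 1.1 and 3.1]).

- Let $D_l$ be immersed discs in a simply connected manifold $Z$, bounded by disjoint framed circles in $\partial Z$. Suppose all intersection numbers $D_l\cdot D_{l'}$ vanish, including the self-intersection numbers defined by the framings. Suppose there are classes $x_l\in H_2(Z)$ with $x_l\cdot D_{l'}=\delta_{ll'}$ and $x_l^2$ even. Then the framed circles bound disjoint Casson handles in $Z$.
- Relative to its attaching region, a Casson handle is homeomorphic to the open two-handle $D^2\times\mathbb R^2$, and it also embeds smoothly in that handle.

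*Proof of Proposition 4.1.* Let $H$ be a regular neighbourhood of $A\cup C$ together with arcs which make it connected. Then $Z=W\setminus\operatorname{int}H$ is simply connected. The Whitney discs give immersed discs $D_1,\dots,D_r$ in $Z$, bounded by circles $\gamma_1,\dots,\gamma_r\subset\partial H$. Give these circles the Whitney framings. As the discs are framed, each $D_l\cdot D_l$ is even.

We first build a model. Attach standard two-handles to $H$ along $\gamma_1,\dots,\gamma_r$, and call the result $H_1$. Inside $H_1$, Whitney moves isotope $A$ to a system $A'$ which meets $C$ in exactly one point of each $A'_i\cap B_i$, and nowhere else. The manifold $H_1$ is a regular neighbourhood of $A'\cup C$ together with arcs: each Whitney disc contributes the arc of the finger move that undoes it. Thus
$$H_1\cong Q\,\natural\,m(S^1\times D^3),\qquad Q=\big(k(S^2\times S^2)\#2\overline{\mathbb{CP}}{}^2\big)\setminus\operatorname{int}D^4,$$
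with $A'\cup C$ in standard position in $Q$.

Choose circles $\gamma_{r+1},\dots,\gamma_{r+m}$ in $\partial H_1$ which cancel the $m$ one-handles. By general position they can be isotoped into $\partial H$, away from the earlier attaching regions. Choose immersed discs $D_l\subset Z$ bounded by them, and frame the circles so that $D_l\cdot D_l=0$. Attaching standard two-handles to $H$ along all the $\gamma_l$ gives $Q$.

Since $H_1(Q;\mathbb Z)=0$ and $H_2(H;\mathbb Z)\to H_2(Q;\mathbb Z)$ is onto, the $\gamma_l$ form a basis of $H_1(H;\mathbb Z)$. Restrict the dual basis of $H^1(H;\mathbb Z)$ to $\partial H$ and take Poincaré duals. This gives closed surfaces in $\partial H$ whose classes $x_l\in H_2(Z)$, suitably oriented, satisfy
$$x_l\cdot D_{l'}=\delta_{ll'},\qquad x_l\cdot x_{l'}=0.$$
These classes are spherical. Adding $\sum_{l'} n_{ll'}x_{l'}$ to $D_l$ changes the matrix $(D_l\cdot D_{l'})$ by $n+n^T$. This matrix is symmetric with even diagonal, so we can make it zero.

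Hence the framed circles $\gamma_l$ bound disjoint Casson handles in $Z$. Let $V\subset W$ be the interior of the union of $H$ with these handles. There are a homeomorphism $V\to\operatorname{int}Q$ and a smooth embedding $V\to\operatorname{int}Q$, both equal to the identity on $\operatorname{int}H$.

Let $U$ be obtained from $V$ by surgery on the $A_i$. The same surgeries turn $W$ into $N$, and turn $\operatorname{int}Q$ into $2\overline{\mathbb{CP}}{}^2\setminus pt$. This gives $U\subset \operatorname{int}N$ and (2). These surgeries replace second homology by $[A]^\perp/[A]$, where $[A]$ is the span of the $[A_i]$. This gives (3).

Let $R$ be obtained from $V$ by surgery on the $B_i$ and by blowing down $E_1$ and $E_2$. The same operations turn $\operatorname{int}Q$ into $\mathbb R^4$. This gives a smooth embedding $R\subset\mathbb R^4$, and (1).

All these operations take place inside a slightly smaller copy of $H$. Let $K_U$ and $K_R$ be what this copy becomes. Then (4) holds. ∎

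## 5 Radial families

### 5.A Strict growth of the constant

Choose a homeomorphism $\theta:\mathbb R^4\to R$, and put $R_t=\theta(\{|x|<t\})$. After rescaling we have $K_R\subset R_1$. Using Proposition 4.1(4), define
$$U_t=K_U\cup(R_t\setminus K_R)\subset U,\qquad t\ge1 .$$
A radial reparametrization shows that $U_t$ is homeomorphic to $U$, and that the inclusions $U_s\subset U_t\subset U$ are homotopy equivalences.

Put $w=w_0|U$. It is odd on $e_1$ and $e_2$. Hence $w=w_2(U)$ and $w^2\equiv2\pmod4$. Let $U_t(n)$ be the blow-up of $U_t$ at $n$ points of $\operatorname{int}K_U$. By Proposition 3.1,
$$\mathrm{YM}(U_t(n),w)\le3/2 .\tag{5.1}$$

**Proposition 5.1.** *For $1\le s<t$ there is $\delta>0$ such that, for all $n\ge0$,*
$$\mathrm{YM}(U_t(n),w)\ge\mathrm{YM}(U_s(n),w)+\delta .$$

*Proof.* The shell $\Sigma=U_t\setminus\overline U_s$ is homeomorphic to $S^3\times\mathbb R$. Choose a piece $J\subset U_t$ with $\overline U_s\subset\operatorname{int}J$. Let $Y\times[0,1]\subset\Sigma$ be an outer collar of $Y\times 0=\partial J$.

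Since $\Sigma$ is simply connected, there is a piece $L\subset\Sigma$ which contains the collar in its interior, and in which all loops of $Y$ are null-homotopic. Fix a metric on $L$, and take $\delta$ from Corollary 1.1 with $\eta=1/4$. None of these choices depends on $n$. We also write $J$ for its blow-up.

Let $K\subset U_s(n)$ be any piece, with any metric $g$. Choose a metric $g'$ on $U_t(n)$ which equals $g$ on $K$ and equals the fixed metric on $L$. Choose a piece $K'\supset J\cup L$. By (5.1), the infimum $y(K',g',w)$ may be computed using connections $A$ with $\mathcal E_{g'}(A;K')<7/4$.

Suppose such a connection had $\mathcal E(A;L)<\delta$. Keep it on $J$, cut it off on the collar, and extend it by the product connection. The new bundle over $U_t(n)$ has $w_2=w$, since it is unchanged on $U_s(n)$. The new connection has energy less than $7/4+1/4=2$. But its Chern–Weil integral is congruent to $2$ modulo $4$ by Lemma 1.2, so its energy is at least $2$. This is a contradiction.

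Thus $\mathcal E(A;L)\ge\delta$. As $K$ and $L$ are disjoint,
$$y(K',g',w)\ge y(K,g,w)+\delta.$$
Take the supremum over $K$ and $g$. ∎

*Proof of Proposition 0.2.* Take $n=0$ in (5.1) and Proposition 5.1, and use Proposition 4.1(2). An open topological embedding preserves the class $w_2$ of the tangent bundle. So the last statement follows from Proposition 0.1. ∎

By (5.1) and Proposition 5.1, the function
$$\lambda(t)=\sup_n\,\mathrm{YM}(U_t(n),w)$$
is finite and strictly increasing.

### 5.B End sums

Let $X$ be as in Theorem 0.2. It is orientable. By considering an exhaustion by connected pieces, we can orient it so that every piece embeds in some $m\overline{\mathbb{CP}}{}^2$ preserving orientation.

For $t>2$, choose properly embedded smooth rays in $R_t\setminus\overline R_2$ and in $X$. The end sum $R_t\natural X$ is obtained by deleting open tubular neighbourhoods of the rays and gluing the resulting boundary copies of $\mathbb R^3$. Since $R_t$ is homeomorphic to $\mathbb R^4$, this manifold is homeomorphic to $X$ [G2, CG]. The same rays define $U_t(n)\natural X$.

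Represent $w$ as the mod $2$ Poincaré dual of a closed surface in $U_1$ which misses the blow-up points. This extends $w$ over $U_t(n)\natural X$.

**Lemma 5.1.** *We have $\sup_n\mathrm{YM}(U_t(n)\natural X,w)=\lambda(t)$. If $X$ is a domain in $\mathbb R^4$, then $R_t\natural X$ is diffeomorphic to a domain in $\mathbb R^4$.*

*Proof.* Deleting a closed tubular neighbourhood of a ray does not change the diffeomorphism type. So $U_t(n)$ embeds smoothly in $U_t(n)\natural X$, respecting $w$.

Conversely, every piece of $U_t(n)\natural X$ lies in a boundary connected sum of a piece of $U_t(n)$ and a piece of $X$. Embed the latter in $m\overline{\mathbb{CP}}{}^2$. Form the connected sum of $U_t(n)$ and $m\overline{\mathbb{CP}}{}^2$ at balls just outside the two pieces, next to the points where they are joined. The boundary connected sum then embeds in $U_t(n+m)$, respecting $w$. This proves the equality.

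For the second statement, place $R_t$ and $X$ in two copies of $S^4$. Form $S^4\#S^4$ at balls inside the two ray neighbourhoods. Join the complements of these neighbourhoods in $R_t$ and $X$ by a thin tube through the neck. The interior of the union is a proper open subset of $S^4$ diffeomorphic to $R_t\natural X$. ∎

### 5.C Counting the quasiconformal types

We need Sullivan's quasiconformal version of the Edwards–Kirby deformation theorem. It holds in every dimension, including four ([Su]; [TV, Section 3]).

> Let $O\subset\mathbb R^4$ be open and $\Gamma\subset O$ compact. If an LQC embedding $h:O\to\mathbb R^4$ is sufficiently close to the inclusion, then there is an LQC embedding with the same image which is the identity near $\Gamma$ and equals $h$ outside a compact subset of $O$.

*Proof of Theorems 0.1 and 0.2.* Choose a connected piece $K\subset R_2$ with $\overline R_1\subset\operatorname{int}K$. Let $\widehat K=K_U\cup(K\setminus K_R)$ be the corresponding piece of $U_2$. For $t>2$ put
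$$X_t=M\#(R_t\natural X),$$
where the connected sum is formed at a fixed ball in $R_1$. Each $X_t$ is homeomorphic to $M\#X$. We claim that each LQC type occurs for at most countably many $t$.

Suppose instead that, for uncountably many $t$, there are LQC homeomorphisms $f_t:X_t\to X_*$ onto one manifold $X_*$. Let $O$ be an open bicollar of $\partial K$ with compact closure in $R_2\setminus\overline R_1$. This last set is an open subset of $\mathbb R^4$ and of every $X_t$.

The restrictions $f_t|\overline O$ lie in the separable metric space $C^0(\overline O,X_*)$. So there are parameters $s$ and $t_i\ne s$ such that $f_{t_i}\to f_s$ uniformly on $\overline O$. The maps $f_s^{-1}f_{t_i}:X_{t_i}\to X_s$ converge to the identity on $\overline O$. By the deformation theorem, for some $t=t_i$ we obtain an LQC homeomorphism
$$h:X_t\to X_s$$
which is the identity near $\partial K$.

The map $h$ preserves the component $M\#\operatorname{int}K$ of the complement of $\partial K$. Hence it carries $(R_t\natural X)\setminus K$ onto $(R_s\natural X)\setminus K$. Extend this restriction by the identity over the $n$-fold blow-up of $\widehat K$. For every $n$ this gives an LQC homeomorphism
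$$U_t(n)\natural X\to U_s(n)\natural X .$$
It fixes the surface dual to $w$, so it preserves $w$. Proposition 0.1, applied to this map and to its inverse, and Lemma 5.1 give $\lambda(t)=\lambda(s)$. This contradicts the strict growth of $\lambda$, and the claim follows.

The interval $(2,\infty)$ is thus partitioned into countable classes, so there are continuum many classes. This proves Theorem 0.2.

For Theorem 0.1, take $M=S^4$, let $X$ be the given domain, and use the second part of Lemma 5.1. The Lipschitz statement follows because locally bi-Lipschitz homeomorphisms are LQC. ∎
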